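\documentclass[11pt,leqno]{article}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\LL}{\mathrm{ll}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\title{Exponentially long radical filtrations\\ for algebraic groups and symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

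\begin{document}
\maketitle

\begin{abstract}
We show that the Loewy lengths of Weyl modules admit no polynomial bound in the rank. For every prime $p>N$, some Weyl module for $\SL_N$ with highest weight in the lowest $p^2$-alcove has Loewy length at least $2^{cN/\log p-2}$, where $c>0$ is an absolute constant, although its Jantzen filtration has at most $N^3$ layers. For every fixed prime $p>4000$ and large $n$, the group algebra $\F_pS_n$ and one of its Specht modules have Loewy length at least $2^{c_p\sqrt n}$, with $c_p>0$. We also disprove Martin's conjecture on blocks of symmetric groups with abelian defect groups, for all large $p$. The proofs realize a binary counter inside the radical of the endomorphism algebra of a parity complex.
\end{abstract}

\section*{Introduction}

Beyond its composition factors, the first thing one wants to know about a Weyl module $\Delta(\lambda)$ in characteristic $p$ is how these factors are stacked. This is recorded by the radical filtration, whose number of layers is the \emph{Loewy length} $\LL(\Delta(\lambda))$. The usual approach is through the Jantzen filtration, which has a sum formula and which the Jantzen conjecture ties to Kazhdan--Lusztig polynomials \cite{An}. J.~Gruber \cite{Gr} used wall-crossing functors to bound the length of the Jantzen filtration. In the lowest $p^2$-alcove, his recursion gives the bound $2^{\ell}-1$, where $\ell$ is the length of the alcove of $\lambda$, and he records an argument of H.H.~Andersen that improves this to $\ell$.

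The available evidence suggests that radical filtrations are just as short. If Lusztig's conjecture holds, then the regular projective indecomposable modules for the Frobenius kernel $G_1$ have Loewy length $2|\Phi^+|+1$ \cite{AK}. For symmetric groups, S.~Martin conjectured that all projective indecomposable modules in a block of weight $w<p$ have Loewy length $2w+1$, and this is known for $w\le3$ (see \cite{Ta}). Lusztig's conjecture can fail for $p$ exponential in the rank \cite{W1}, but that result does not say how long radical filtrations can become.

We show that they can be exponentially long. For $m\geq1$, put
\[ N(m,p)=\big\lceil 336\,(m+1)\log_2(p+1)\big\rceil . \]

\noindent\textbf{Theorem A.} \textit{Let $p>N\ge N(m,p)$. There is an element $x\in S_N$ such that the Weyl module for $\SL_N$ of highest weight $(p-1)\rho+x\rho$ has Loewy length at least $2^m$. One of the layers of its Jantzen filtration has Loewy length at least $2^m/N^3$.}
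\medskip

When $p$ is polynomial in $N$, the lower bound is $2^{cN/\log N}$. The Loewy length of these modules is at most $2^{N^3}$ (Remark \ref{rem:upper}), so it is the exponential bound, and not the linear one, that has the right shape for the radical filtration. Our second result allows the characteristic to be fixed.
\medskip

\noindent\textbf{Theorem B.} \textit{Let $p>4000$ and $n\ge p\cdot N(m,p)^2$. Then $\F_pS_n$ has Loewy length at least $2^m$. Some Specht module for $S_n$, and some Weyl module of degree $n$ for $\GL_n$, has Loewy length at least $2^m/n^2$.}
\medskip

\noindent\textbf{Corollary.} \textit{There is a constant $c>0$ such that, for every large prime $p$, some block of a symmetric group of weight $w<p$ has Loewy length at least $2^{c\sqrt p/\log p}$. In particular, Martin's conjecture is false.}
\medskip

Such a block is derived equivalent to the principal block of $S_p\wr S_w$ \cite{CR}, whose Loewy length is $2w+1$. Thus the equivalences that prove Brou\'e's conjecture for symmetric groups can change the Loewy length by more than any polynomial in $p$ and $w$.

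Here is the idea. Suppose that $t_1,\dots,t_m$ are cohomology classes on a resolution of a Schubert variety, and that the normal bundle of a fibre has Euler class $\prod_i(p\,t_i+t_{i+1})$, with $t_{m+1}=0$. Modulo $p$, all local intersection forms vanish, so the direct image of the constant sheaf does not split, and maps through smaller Schubert varieties lie in the radical. One such map turns $t_i^2$ into $t_{i+1}$. This is the carry of a binary counter, and counting to $2^m$ gives a very long non-zero product of radical elements. Section \ref{sec:counter} implements the coefficient $p$ at a cost of $O(\log p)$. Sections \ref{sec:layout} and \ref{sec:geometry} realize the construction in a flag variety with only $O(\log p)$ steps, which is what allows $p$ to be fixed. Sections \ref{sec:weyl} and \ref{sec:sym} pass to representations, by theorems of W.~Soergel and of S.~Riche and G.~Williamson.

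The closest earlier work is Williamson's torsion explosion \cite{W1,W2}, from which we take the idea of prescribing intersection forms as Euler classes on smooth fibres. Non-perverse parity sheaves on flag varieties were found in \cite{Mc}, and \cite{BT} shows that torsion is ubiquitous. Non-semisimple Jantzen layers of Verma modules, for non-dominant deformation directions, appear in \cite{W3}. Exponentially large first extension groups, which make radical layers wide, are constructed in \cite{GLTV}. Our wiring diagrams are related to the toric Richardson varieties of \cite{GKS,El}, and the doubling recursion is familiar from abstract quasi-hereditary algebras \cite{DR}. We know of no earlier superpolynomial lower bound for the Loewy lengths in Theorems A and B. We do not treat the primes below $4000$, and we have not optimized the constants.

\section*{Notation}

Throughout, $p>4000$ is a prime (this is automatic in Theorem A), and $k$ is a finite field of characteristic $p$. Loewy lengths are unchanged by extending $k$, and they are subadditive in short exact sequences. They do not increase under an exact functor that sends simple objects to simple objects or zero. In particular, they do not increase on passing from an algebra $A$ to $eAe$, for an idempotent $e$, or to a quotient of $A$. We write $\Delta(\lambda)$, $L(\lambda)$ and $T(\lambda)$ for the Weyl, simple and indecomposable tilting modules of $G=\SL_N$; see \cite{Ja}.

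Varieties are either complex, with the classical topology, or defined over an algebraically closed field of characteristic different from $p$, with the \'etale topology. Our arguments apply in both settings. Sheaves have coefficients in $k$, and $\Hom^\bullet$ denotes morphisms of all degrees. We use the following facts about parity complexes on a partial flag variety, stratified by its Schubert cells \cite[Corollary 2.9, Proposition 2.11, \S4.1]{JMW}.
\begin{itemize}
\item[(P1)] Up to shift, there is one indecomposable parity complex $\cE_x$ for each cell $C_x$. It is supported on $\overline{C_x}$ and is constant of rank one on $C_x$. The direct image of the constant sheaf on a generalized Bott--Samelson variety is a parity complex.
\item[(P2)] Restriction to an open union of strata is surjective on $\Hom^\bullet$ between parity complexes, and it sends indecomposable parity complexes to indecomposable ones or to zero.
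\end{itemize}

\section{A counter}\label{sec:counter}

Let $\Gamma=(I,E)$ be a finite simple graph in which every vertex $v$ has a \emph{dimension} $n_v\ge1$. For $U\subseteq I$, set
\[ \Lambda_U=k[t_v\mid v\in U]/(t_v^{n_v}),\qquad \Lambda=\Lambda_I=\Lambda_U\otimes\Lambda_{I\setminus U},\qquad e_U=\prod_{uv\in E,\ \{u,v\}\cap U\neq\varnothing}(t_u+t_v)\in\Lambda . \]
Let $\bar e_U\in\Lambda_U$ be obtained from $e_U$ by setting $t_v=0$ for all $v\notin U$.

\begin{Definition}
We call $\Gamma$ \emph{rigid} if $\bar e_U=0$ for every set $U$ that meets an edge. A \emph{gate} is an operator $f\mapsto(\varphi\otimes\mathrm{id})(e_Uf)$ on $\Lambda$, where $U$ meets an edge and $\varphi$ is a homogeneous linear endomorphism of $\Lambda_U$.
\end{Definition}

We construct a rigid graph with a long non-zero product of gates, starting from a system of linear forms. Write
\[ p=\sum_{j=0}^{\kappa-1}d_j2^j\qquad\text{with } d_j\in\{1,2\} . \]
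Such an expansion is found by repeatedly subtracting $1$ or $2$ and halving, and $\kappa\le\log_2(p+1)$. For each \emph{level} $i=1,\dots,m+1$, take three \emph{strings} $u$, each consisting of variables $z_{u,0},\dots,z_{u,\kappa-1}$. For $i\le m$, take one more variable $w_i$ of level $i$, and put $w_{m+1}=0$. Let $R$ be the polynomial ring over $k$ in these variables, modulo their squares. Put
\[ \eta_u=2\sum_jd_jz_{u,j},\qquad \zeta_i=\sum_{u\text{ of level }i}z_{u,0}. \]
The \emph{forms} of our system are
\[ \mu_{u,j}=4z_{u,j-1}+2z_{u,j}\ \ (1\le j<\kappa),\qquad \alpha_i=2w_i+\sum_{u\text{ of level }i}\eta_u\ \ (i\le m+1),\qquad \beta_i=2w_i+2\zeta_{i+1}\ \ (i\le m). \]
We write $a_{\ell z}$ for the integer coefficient of a variable $z$ in a form $\ell$. It is either $0$ or at least $2$. The sum $a_\ell=\sum_za_{\ell z}$ is at most $12\kappa+2<p$.

Let $\omega_u=\prod_j\mu_{u,j}$. Since $z_{u,j}\mu_{u,j}=2z_{u,j-1}\mu_{u,j}$ in $R$, we have $z_{u,j}\omega_u=2^jz_{u,0}\omega_u$, and so
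\begin{equation}\label{eq:string}
z_{u,0}\,\omega_u=2^{\kappa-1}\prod_jz_{u,j}\neq0,\qquad \eta_u\omega_u=2p\,z_{u,0}\,\omega_u=0 .
\end{equation}

\begin{Lemma}\label{lem:forms}
Let $Z$ be a non-empty set of variables. The product of all forms that involve a variable in $Z$ vanishes when the variables outside $Z$ are set to zero.
\end{Lemma}
\begin{proof}
Denote this specialization by a bar, and let $i$ be the largest level that meets $Z$. The product contains $\bar\alpha_i$. If $w_i\in Z$, it also contains $\bar\beta_i=2w_i$. In either case, it is a multiple of $(\sum_u\bar\eta_u)\prod_u\omega'_u$. Here $u$ runs over the strings of level $i$, and $\omega'_u$ is the product of those $\bar\mu_{u,j}$ for which $\mu_{u,j}$ involves a variable in $Z$.

It suffices to check that $\bar\eta_u\omega'_u=0$. This is clear if $Z$ misses $u$, and it is \eqref{eq:string} if $Z$ contains $u$. Otherwise, $\omega'_u$ has degree at least $|Z\cap u|$, since a proper subset of the vertices of a path meets at least that many edges. Then $\bar\eta_u\omega'_u$ vanishes for degree reasons.
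\end{proof}

Now we define the graph $\Gamma_m$. It has a vertex $y_\ell$ of dimension $a_\ell$ for each form $\ell$, and all its other vertices have dimension $2$. A \emph{leg} is a path with five new interior vertices.
\begin{itemize}
\item For $z=z_{u,j}$, take a vertex $z$ and join it to each $y_\ell$ by $a_{\ell z}$ legs.
\item For $z=w_i$, take two vertices $w_i$ and $w_i'$. Join $w_i$ to $y_{\alpha_i}$ by two legs, and $w_i'$ to $y_{\beta_i}$ by two legs. Let $b_i$ be the neighbour of $w_i$ on one of its legs, and add an edge $b_iw_i'$.
\end{itemize}
After deleting the $y_\ell$, what remains is one tree $T_z$ for each variable $z$. There are $a_{\ell z}$ edges between $T_z$ and $y_\ell$, and all vertices of $T_z$ have degree at least $2$ in $\Gamma_m$.

Let $\tau_z$ be the product of $t_u+t_v$ over the edges $uv$ of $T_z$. A tree has a unique orientation away from a given root, so $t_v\tau_z=\prod_{u\in T_z}t_u$ for every $v\in T_z$. Hence, in an expression that is multiplied by $\tau_z$, we may replace all the $t_v$ with $v\in T_z$ by the single variable $z$ of square zero, and the product is non-zero exactly when the new expression is non-zero. Writing $y$ also for the class $t_{y_\ell}$, the edges at $y_\ell$ then contribute
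\begin{equation}\label{eq:y}
\prod_z(y+z)^{a_{\ell z}}=\sum_{r=1}^{a_\ell}y^{a_\ell-r}\,\frac{\ell^{\,r}}{r!}.
\end{equation}
This is a multiple of $\ell$, and the coefficient of $y^{a_\ell-1}$ in it is $\ell$.

\begin{Lemma}\label{lem:rigid}
The graph $\Gamma_m$ is rigid.
\end{Lemma}
\begin{proof}
Let $U\ne\varnothing$, and let $Z$ be the set of variables $z$ with $T_z\subseteq U$. For $z\in Z$, the product $\bar e_U$ contains $\tau_z$. For $z\notin Z$, at least $|T_z\cap U|$ edges of $T_z$ meet $U$, so their contribution to $\bar e_U$ is killed by every $t_v$ with $v\in T_z$. In the factors that come from edges at the $y_\ell$, we may therefore replace $t_v$, for $v\in T_z$, by $z$ if $z\in Z$ and by $0$ otherwise.

Suppose that $Z\neq\varnothing$. If some form $\ell$ involves a variable $z\in Z$ and $y_\ell\notin U$, then we get a factor $z^{a_{\ell z}}=0$. Otherwise, $\bar e_U=0$ by \eqref{eq:y} and Lemma \ref{lem:forms}.

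Suppose that $Z=\varnothing$. If $U$ contains some $y_\ell$, then its factor \eqref{eq:y} is zero. If not, then $U$ spans a forest whose vertices have dimension $2$ and have degree at least $2$ in $\Gamma_m$. So more than $|U|$ edges meet $U$, and $\bar e_U=0$ for degree reasons.
\end{proof}

\begin{Lemma}\label{lem:counter}
There is a product of $2^m-1$ gates for $\Gamma_m$ that is non-zero.
\end{Lemma}
\begin{proof}
For $i\le m$, let $U_i$ consist of the trees $T_z$ with $z$ of level at most $i$, together with the vertices $y_\ell$ adjacent to them. Exactly six edges leave $U_i$. They join $y_{\beta_i}$ to the trees $T_{z_{u,0}}$ with $u$ of level $i+1$. Let $\sigma_{i+1}$ be the sum of the six classes $t_v$ at their outer ends. The component of $e_{U_i}$ of degree one in the variables outside $U_i$ is $c_i\sigma_{i+1}$, where $c_i\in\Lambda_{U_i}$ is obtained from $e_{U_i}$ by replacing the six corresponding factors by $t_{y_{\beta_i}}^5$.

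Put $f_1=1$, and $f_i=\sigma_i^2\in\Lambda_{U_i}$ for $i>1$. We claim that $c_if_i\neq0$. Use the factors $\tau_z$ to pass to the variables $z$, so that $\sigma_i$ becomes $2\zeta_i$, and take the coefficient of the top power of each $t_{y_\ell}$. For $\ell=\beta_i$ this gives a factor $1$, and for the other forms it gives a factor $\ell$, by \eqref{eq:y}. So $c_i$ becomes
\[ \prod_u\omega_u\cdot\prod_{j\le i}\alpha_j\cdot\prod_{j<i}\beta_j=\prod_u\omega_u\cdot\prod_{j\le i}2w_j\cdot\prod_{2\le j\le i}2\zeta_j , \]
where $u$ runs over the strings of level at most $i$, and we have used \eqref{eq:string}. The product of $\zeta_j^3$ with the three $\omega_u$ of level $j$ is $6\prod_uz_{u,0}\omega_u\neq0$. Different levels involve different variables, and the claim follows.

Choose a homogeneous endomorphism $\varphi_i$ of $\Lambda_{U_i}$ that sends $c_if_i$ to $1$ and vanishes in all other degrees. Let $D_i$ be the corresponding gate. Then $D_i(f_i)=\sigma_{i+1}$. Define
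\[ W_1=D_1,\qquad W_{i+1}=D_{i+1}W_iW_i , \]
so that $W_i$ is a product of $2^i-1$ gates. We have $W_1(1)=\sigma_2$. The operator $W_i$ is linear over $\Lambda_{I\setminus U_i}$, which contains $\sigma_{i+1}$. So $W_i(1)=\sigma_{i+1}$ implies
\[ W_{i+1}(1)=D_{i+1}(\sigma_{i+1}^2)=\sigma_{i+2}. \]
By induction, $W_m(1)=\sigma_{m+1}\ne0$.
\end{proof}

\section{Wiring diagrams}\label{sec:layout}

Arrange the vertices of a graph $\Gamma$ in a row. We allow two moves on a pair of neighbours in the row. In a \emph{crossing} they exchange places, and in a \emph{touch} they stay where they are. In both cases we say that they \emph{meet}.

\begin{Definition}
A \emph{layout} of $\Gamma$ consists of an initial order, a sequence of moves and a colouring $c\colon I\to\mathbb Z$, such that:
\begin{itemize}
\item[(L1)] any two vertices meet at most once, and the pairs that touch are the edges of $\Gamma$;
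\item[(L2)] in each touch, the left vertex has dimension at least $2$ and the right vertex has dimension $2$;
\item[(L3)] the colours increase weakly along the final order, and vertices of the same colour never meet.
\end{itemize}
\end{Definition}

\begin{Lemma}\label{lem:layout}
The graph $\Gamma_m$ has total dimension at most $N(m,p)-2$, and it has a layout with colours in $\{0,\dots,p-2\}$. Such a layout still exists after adding isolated vertices of dimension one, with arbitrarily prescribed colours in this set.
\end{Lemma}
\begin{proof}
Removing the edges $b_iw_i'$ cuts $\Gamma_m$ into $m+1$ \emph{pieces}. The $i$th piece contains the strings of level $i$, as well as $w'_{i-1}$ (if $i>1$) and $b_i$ (if $i\le m$). It has at most $18(\kappa-1)+(12\kappa+2)+8=30\kappa-8$ legs, at most $3\kappa+2$ vertices $z_{u,j},w_i,w'_{i-1}$, and at most $3\kappa-1$ vertices $y_\ell$. So it has fewer than $156\kappa$ vertices. Its total dimension is at most $11(30\kappa-8)+2(3\kappa+2)=336\kappa-84$, which proves the first claim.

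Label the vertices along each leg $X,Z,Y,Z,X,Z,Y$, ending at $y_\ell$. This exhibits a piece as a simple bipartite graph with parts $X_1,\dots,X_r$ and $Y_1,\dots,Y_s$, in which each edge $X_gY_h$ has been subdivided by a vertex $Z_{gh}$. Number the vertices so that $X_1=w'_{i-1}$ and $Z_{rs}=b_i$, whenever these exist. Note that $r>1$. Start with the order
\[ X_1,\ X_r,X_{r-1},\dots,X_2,\ \ Y_1,Z_{11},\dots,Z_{r1},\ \ \dots,\ \ Y_s,Z_{1s},\dots,Z_{rs}, \]
omitting the $Z_{gh}$ that do not exist, and place the pieces side by side. Then $b_i$ is immediately to the left of $w_i'$. We begin by letting these pairs touch.

Next, work in each piece separately. Let $X_1$ cross $X_r,\dots,X_2$. Then, for $g=1,\dots,r$ in turn, move a \emph{train} to the right through the blocks that start with $Y_1,\dots,Y_s$. The train consists of $X_g$, followed by the vertices $Z_{gh}$ that it has collected. When it arrives immediately to the left of $Y_h$, perform the following step $(g,h)$.
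\begin{enumerate}
\item If $Z_{gh}$ exists, it touches $Y_h$.
\item The vertex $Y_h$ crosses the whole train.
\item If $Z_{gh}$ exists, it crosses the $Z$-vertices of the train, touches $X_g$ and joins the train.
\item The vertices $Z_{g'h}$ with $g'>g$ cross the whole train.
\end{enumerate}
In step $(g,h)$, a vertex $X_g$ or $Z_{gh'}$ with $h'\le h$ meets a vertex $Y_h$ or $Z_{g'h}$ with $g'\geq g$. Such a pair meets at most once in the step, and it determines $(g,h)$. So (L1) and (L2) hold. The piece ends in the order $Y_1,\dots,Y_s$, train $r$, \dots, train $1$. In particular, $Z_{rs}$ ends to the left of $X_1$.

Colour each piece by consecutive integers along this order, giving $b_i$ the colour $0$ and starting the last piece with the colour $1$. Then $c(w_i')>0=c(b_i)$ for all $i$. All colours lie in an interval of $312\kappa\le p-1$ integers, which we translate into $\{0,\dots,p-2\}$. Put the isolated vertices at the right end of the row.

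Finally, sort the whole row by colour, crossing only neighbours whose colours are strictly decreasing. Two vertices of the same piece do not cross during the sorting, and neither do $b_i$ and $w_i'$. No other pair has met before. Hence (L1) is preserved, and (L3) holds.
\end{proof}

\section{Gates as morphisms of parity complexes}\label{sec:geometry}

Fix a graph $\Gamma$ with a layout. Let $V=\bigoplus_{v\in I}V_v$, with $\dim V_v=n_v$, and let $H=\GL(V)$. Let $P_0\subseteq H$ be the stabilizer of the flag of partial sums of the $V_v$ in the initial order, and choose a Borel subgroup $B\subseteq P_0$. Let $P$ be the stabilizer of the flag $o$ with terms $\bigoplus_{c(v)\le j}V_v$. We view $o$ as a point of $H/P$.

Let $F=\prod_v\mathrm{Fl}(V_v)$ be the product of the complete flag varieties. We identify it with the variety of complete flags that refine the initial partial flag. Let $t_v\in H^2(F)$ be the first Chern class of the quotient of $V_v$ by the tautological hyperplane. Then $H^\bullet(\mathrm{Fl}(V_v))$ is free over $k[t_v]/(t_v^{n_v})$, with a basis containing $1$, and $\Lambda$ is a subring of $H^\bullet(F)$.

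An order on $I$ and a point $f\in F$ determine a complete flag in $V$, by concatenation. We divide a crossing of $u$ and $v$ into $n_un_v$ \emph{steps}, passing through shuffles of the flags $f_u$ and $f_v$, so that each step changes one subspace. A touch counts as one step, and its position is that of the subspace between the two vertices. Let $j_1,\dots,j_l$ be the positions of all the steps.

For $S\subseteq E$, let $X_S$ be the variety of sequences $(\Phi_0,\dots,\Phi_l)$ of complete flags such that $\Phi_0\in F$, the flags $\Phi_{i-1}$ and $\Phi_i$ agree outside position $j_i$, and $\Phi_{i-1}=\Phi_i$ if step $i$ is a touch that is not in $S$. This is a generalized Bott--Samelson variety with an action of $P_0$, and
\begin{equation}\label{eq:dim}
\dim X_S=\dim F+|S|+\sum_{u,v\text{ cross}}n_un_v .
\end{equation}
Let $\pi_S\colon X_S\to H/P$ send a sequence to the partial flag underlying $\Phi_l$. By (P1), $K_S=\pi_{S*}k$ is a parity complex.

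The big cell of $H/P$ around $o$ is identified with the group $1+\bigoplus_{c(u)<c(v)}\Hom(V_u,V_v)$. Multiplication identifies this group with $M\times\cS$, where $\cS$ is the subgroup given by the pairs with $u$ initially to the left of $v$, and $M\subseteq P_0$ is given by the other pairs. By (L1) and (L3), the latter are exactly the pairs that cross. We view $\cS$ as a subvariety of $H/P$. The set $\Omega=P_0\cdot\cS=P_0\cdot M\cS$ is an open union of $B$-orbits.

For an edge $e$ with left vertex $u$ and right vertex $v$, let $\cL_e$ be the line bundle on $F$ of maps $V_u\to V_v$ that kill the hyperplane of $f_u$ and take values in the line of $f_v$. As $n_v=2$, we have $c_1(\cL_e)=-(t_u+t_v)$. Let $\cT_S$ be the total space of $\bigoplus_{e\in S}\cL_e$. Since $u$ and $v$ do not cross, the map $(f,(\xi_e))\mapsto(f,1+\sum_e\xi_e)$ embeds $\cT_S$ as a closed subvariety of $F\times\cS$.

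\begin{Lemma}\label{lem:slice}
The map $(\Phi_0,\pi_S)$ is an isomorphism from $\pi_S^{-1}(\cS)$ onto $\cT_S$.
\end{Lemma}
\begin{proof}
Let $(f,(\xi_e))\in\cT_S$. All products $\xi_e\xi_{e'}$ vanish, because the line of a flag $f_v$ is contained in its hyperplane. Define $\Phi_i$ by applying $1+\sum\xi_e$, summed over the touches in $S$ up to step $i$, to the flag given by $f$ and the order or shuffle reached at step $i$. At a touch $e$, the element $1+\xi_e$ changes that flag only in the position of the touch. So we obtain a morphism $\cT_S\to\pi_S^{-1}(\cS)$. Its composite with $(\Phi_0,\pi_S)$ is the inclusion into $F\times\cS$, so it is a closed embedding.

By equivariance, $M\times\pi_S^{-1}(\cS)$ is isomorphic to an open subset of $X_S$. Hence $\pi_S^{-1}(\cS)$ is smooth and irreducible, of dimension $\dim F+|S|$ by \eqref{eq:dim}. This is the dimension of $\cT_S$.
\end{proof}

\begin{Lemma}\label{lem:support}
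If $\Gamma$ is rigid and $S\ne E$, then $K_E|_\Omega$ and $K_S|_\Omega$ have no common indecomposable summand, even up to shift.
\end{Lemma}
\begin{proof}
Let $Y\subseteq\cS$ be the image of $\cT_E$. For $S'\subseteq E$, let $Y_{S'}\subseteq Y$ be the locus where $\xi_e\neq0$ exactly for $e\in S'$. The connected group $\prod_v\GL(V_v)\times\mathbb G_m^E$ acts compatibly on $\cT_E$ and $Y$, and its orbits in $Y$ are the $Y_{S'}$.

By the Krull--Schmidt theorem, a connected group that preserves the isomorphism class of a complex also preserves the support of each of its summands. So the support of a common summand is $P_0$-stable, and therefore meets $\cS$. Its restriction to $\cS$ is a non-zero summand $\mathcal K$ of $K_E|_\cS$, whose support is a union of orbits $Y_{S'}$ with $S'\subseteq S$. Choose a maximal such $S'$ and a point $\xi^0\in Y_{S'}$. Let
\[ \mathcal N=\{\xi\in Y\mid \xi_e=\xi_e^0\text{ for }e\in S'\}. \]
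Then $\mathcal K|_{\mathcal N}$ is a non-zero summand of $K_E|_{\mathcal N}$ that is supported at $\xi^0$. Hence the natural map from the costalk to the stalk of $K_E|_{\mathcal N}$ at $\xi^0$ is non-zero.

Let $U$ be the set of vertices that lie on no edge of $S'$. The fibre $F'\subseteq F$ over $\xi^0$ is obtained by fixing the hyperplane of $f_v$ for each $v\notin U$. By Lemma \ref{lem:slice}, the preimage of $\mathcal N$ is the total space of $\bigoplus_{e\notin S'}\cL_e$ over $F'$. By base change and the Thom isomorphism, the map from the costalk to the stalk is multiplication on $H^\bullet(F')$ by the Euler class
\[ \pm\prod_{uv\notin S'}(t_u+t_v),\qquad\text{where } t_v=0 \text{ for } v\notin U. \]
If an edge outside $S'$ has both ends outside $U$, this class is zero. Otherwise, the edges outside $S'$ are exactly those that meet $U$, and there is at least one. Then the class is $\pm\bar e_U=0$. In both cases we have a contradiction.
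\end{proof}

The stalk of $K_E$ at $o$ is $H^\bullet(F)$, and we identify it with its dual by Poincar\'e duality.

\begin{Lemma}\label{lem:gate}
Suppose that $\Gamma$ is rigid. For every gate $D$, there is an element of the radical of $\End^\bullet(K_E)$ whose transpose action on $H^\bullet(F)$ preserves $\Lambda$ and restricts to $D$.
\end{Lemma}
\begin{proof}
Let $D$ be given by $U$ and $\varphi$, and let $S\neq E$ be the set of edges that do not meet $U$. Write $F=F_U\times F_{I\setminus U}$. The closed embedding of smooth varieties $X_S\subseteq X_E$ gives a restriction morphism $K_E\to K_S$ and a Gysin morphism $K_S\to K_E[2|E\setminus S|]$. By Lemma \ref{lem:slice}, the first acts on the stalk $H^\bullet(F)$ as the identity. Their composite on $K_S$ is the Euler class of the normal bundle, so the second acts as multiplication by $\pm e_U$.

Consider the $P_0$-equivariant map $(\Phi_0,\pi_S)\colon\pi_S^{-1}(\Omega)\to F\times\Omega$. Over $\cS$ it is a closed embedding with image $\cT_S$, and the equations of $\cT_S$ do not involve the factor $F_U$. The group $P_0$ acts on the two factors of $F$ separately, and the translates of $M\cS$ cover $\Omega$. So the map is a closed embedding, with image of the form $F_U\times X'$ for some $X'\subseteq F_{I\setminus U}\times\Omega$. By the K\"unneth formula, every homogeneous linear endomorphism $\psi$ of $H^\bullet(F_U)$ induces an endomorphism of $K_S|_\Omega$, which acts on the stalk at $o$ as $\psi\otimes\mathrm{id}$.

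Composing restriction, $\psi$ and the Gysin morphism, we obtain an element of $\End^\bullet(K_E|_\Omega)$ whose transpose action is $f\mapsto\pm(\psi^{\mathrm t}\otimes\mathrm{id})(e_Uf)$. Choose $\psi$ so that $\pm\psi^{\mathrm t}$ extends $\varphi$. This element factors through $K_S|_\Omega$, so it lies in the radical by Lemma \ref{lem:support}. By (P2), the map $\End^\bullet(K_E)\to\End^\bullet(K_E|_\Omega)$ is a surjection of finite-dimensional algebras. It therefore maps the radical onto the radical, and we can lift our element.
\end{proof}

Adding isolated vertices of dimension one affects neither rigidity nor the gates. So Lemmas \ref{lem:rigid}, \ref{lem:counter}, \ref{lem:layout} and \ref{lem:gate} give the following result.

\begin{Theorem}\label{thm:geometric}
Let $N\geq N(m,p)$. Add isolated vertices of dimension one to $\Gamma_m$ to reach total dimension $N$, and take any layout as in Lemma \ref{lem:layout}. Then the parity complex $K=K_E$ on $\GL_N/P$ has the property that $\big(\rad\,\End^\bullet(K)\big)^{2^m-1}$ acts non-trivially on the stalk of $K$ at $o$.
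\end{Theorem}

\section{Weyl modules}\label{sec:weyl}

Let $p>N$, and put $\lambda_x=(p-1)\rho+x\rho$ for $x\in S_N$. Soergel's modular category $\cO$ is a quotient of a Serre subcategory of the category of $G$-modules. It is a highest weight category for the opposite of the Bruhat order. Its standard objects $M_x$ and its simple objects $L_x$ are the images of $\Delta(\lambda_x)$ and $L(\lambda_x)$. We use the following theorem of Soergel \cite{So}; see also \cite[Theorems 2.1 and 2.4, \S2.3]{AR}. The projective covers $P_x$ of the $L_x$ satisfy
\begin{equation}\label{eq:soergel}
\Hom_\cO(P_y,P_x)\cong\Hom^\bullet(\cE_y,\cE_x),
\end{equation}
compatibly with composition, where the $\cE_x$ are the indecomposable parity complexes on the complete flag variety $\GL_N/B$. So we may view the objects of $\cO$ as contravariant functors on parity complexes, ignoring the grading.

\begin{proof}[Proof of Theorem A]
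Let $K$ and $o$ be as in Theorem \ref{thm:geometric}, and let $q\colon\GL_N/B\to\GL_N/P$ be the projection. By the projection formula and the Leray--Hirsch theorem, the algebra $\End^\bullet(q^*K)$ is generated by $q^*\End^\bullet(K)$ and the central image of $H^\bullet(\GL_N/B)$. Hence $q^*\big(\rad\,\End^\bullet(K)\big)$ generates a nilpotent ideal, and so it lies in the radical.

Choose a point $o'$ above $o$, and let $C_x$ be the cell that contains it. Let $Q\in\cO$ be the functor that sends a parity complex $\cE$ to the dual of its stalk at $o'$. The $(2^m-1)$st power of the radical of $\End^\bullet(q^*K)$ acts non-trivially on $Q(q^*K)$. Therefore $\LL(Q)\ge2^m$.

On the open set $\bigcup_{y\ge x}C_y$, the cell $C_x$ is closed and $\cE_x$ restricts to a shift of $k_{C_x}$. So (P2) gives a natural surjection
\[ \Hom^\bullet(\cE,\cE_x)\longrightarrow\Hom^\bullet(\cE|_{C_x},k_{C_x})\cong Q(\cE). \]
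By \eqref{eq:soergel}, $Q$ is a quotient of $P_x$. Also $Q(\cE_y)=0$ unless $y\geq x$, so all composition factors of $Q$ are of the form $L_y$ with $y\geq x$. The largest quotient of $P_x$ with this property is $M_x$. Thus
\[ \LL(\Delta(\lambda_x))\ge\LL(M_x)\ge\LL(Q)\ge2^m. \]

The weight $\lambda_x$ is $p$-regular and lies in the lowest $p^2$-alcove. For each positive root $\beta$, at most $\langle\rho,\beta^\vee\rangle$ hyperplanes of direction $\beta$ separate it from the fundamental alcove. So its alcove has length at most $\binom{N+1}3$. By \cite[Remark 5.13]{Gr}, the Jantzen filtration of $\Delta(\lambda_x)$ has at most $\binom{N+1}3+1\le N^3$ non-zero layers. The last claim follows by subadditivity.
\end{proof}

\begin{Corollary}
If $p\ge2N$ and $N\ge N(m,p)$, then the restricted enveloping algebra of $\mathfrak{sl}_N$ has Loewy length at least $2^m$.
\end{Corollary}
\begin{proof}
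Let $L(\mu_0)\otimes L(\mu_1)^{(1)}$ be a composition factor of $\Delta(\lambda_x)$, with $\mu_0$ restricted. As $\mu_0+p\mu_1\le p\rho$, we have $\langle\mu_1+\rho,\theta^\vee\rangle\le2N-2<p$ for the highest root $\theta$. By the linkage principle, there are no non-split extensions between such modules $L(\mu_1)$. Each layer of the $G_1$-socle series of $\Delta(\lambda_x)$ is a sum of modules $L(\mu_0)\otimes A^{(1)}$, so it is semisimple over $G$. Now apply Theorem A.
\end{proof}

\begin{Remark}\label{rem:upper}
A Weyl module with $p$-regular highest weight in an alcove of length $\ell$ has Loewy length at most $2^\ell$, by the standard argument for quasi-hereditary algebras (compare \cite{DR}). Indeed, let $\mathcal C_j$ be the Serre subcategory of the linkage class that is generated by the simple modules with highest weights in alcoves of length at most $j$. Let $l_j$ be the largest Loewy length in $\mathcal C_j$. The Weyl modules for alcoves of length $j$ are projective in $\mathcal C_j$, and their radicals lie in $\mathcal C_{j-1}$. Every object of $\mathcal C_j$, modulo the sum of the images of these Weyl modules, lies in $\mathcal C_{j-1}$. So $l_0=1$ and $l_j\le2l_{j-1}+1$, which gives $1+l_{\ell-1}\le2^\ell$.
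\end{Remark}

\section{Symmetric groups}\label{sec:sym}

When $p\le N$, we replace Soergel's theorem by the following result of Riche and Williamson \cite[Theorem 7.4 and \S8]{RW}, which holds for all $p$. Let $\mathrm{Gr}$ be the affine Grassmannian of $\mathrm{PGL}_N$, with loop variable $t$, in the \'etale setting. The fixed points of the $p$th roots of unity, acting by loop rotation, form a disjoint union of partial affine flag varieties for the loop group in the variable $t^p$. On these, the indecomposable Iwahori--Whittaker parity complexes $\cE^{\mathrm{IW}}_\mu$ are indexed by the Iwahori orbits of the points $t^\mu$, for $\mu$ strictly dominant. There are isomorphisms
\begin{equation}\label{eq:rw}
\Hom_G\big(T(\mu-\rho),T(\mu'-\rho)\big)\cong\Hom^\bullet\big(\cE^{\mathrm{IW}}_\mu,\cE^{\mathrm{IW}}_{\mu'}\big),
\end{equation}
compatible with composition. The statement (P2) also holds for these complexes.

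\begin{Lemma}\label{lem:tilting}
Let $a\in\{0,\dots,p-2\}^N$, and let $P\subseteq\GL_N$ be a parabolic subgroup whose block sizes are the multiplicities of the entries of $a$, in order. Let $\nu\in\mathbb Z^N$ be strictly decreasing. Then the algebra $\End^\bullet(\bigoplus_x\cE_x)$ of $\GL_N/P$ is a quotient of
\[ \End_G\Big(\bigoplus_{a'\in S_Na}T(p\nu+a'-\rho)\Big). \]
\end{Lemma}
\begin{proof}
The entries of $a$ differ by less than $p$. So the fixed point component that contains $t^{p\nu+a}$ maps to the affine Grassmannian of the loop group in $t^p$, and the fibre over $t^{p\nu}$ is a copy of $\GL_N/P$, with torus-fixed points $t^{p\nu+a'}$. (Reversing the order of the blocks gives an isomorphic stratified variety.)

Let $Z$ be the preimage of the Iwahori orbit of $t^{p\nu}$. It is the product of an affine space and $\GL_N/P$. Its Iwahori orbits are the products of this affine space with the Schubert cells. As $\nu$ is strictly dominant, the Whittaker character is trivial on the stabilizer of $t^{p\nu}$. Therefore restriction to the fibre identifies the Iwahori--Whittaker parity complexes on $Z$ with the parity complexes on $\GL_N/P$.

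The complexes $\cE^{\mathrm{IW}}_{p\nu+a'}$ are supported on $\overline Z$, in which $Z$ is open. By (P2), they restrict to the indecomposable parity complexes on $Z$, and restriction is surjective on morphisms. Now apply \eqref{eq:rw}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Put $N=N(m,p)$ and $\delta=(N-1,\dots,1,0)$. Let $a$ be the list of colours of a layout in Theorem \ref{thm:geometric}, in which the colour of $v$ is repeated $n_v$ times. At least two isolated vertices have been added, and we are free to choose their colours. So we can arrange that
\[ n_0=(p-1)\tbinom N2+\sum_ia_i \]
is congruent to $n$ modulo $p$. Since $n_0\le pN^2\le n$, we can write $n=n_0+pj$ with $j\ge0$. Let $\nu=\delta+(j,0,\dots,0)$. For each permutation $a'$ of $a$, the sequence $p\nu+a'-\delta$ is a partition of $n$ with distinct parts, and so it is $p$-regular.

Let $V$ be the natural $G$-module. The tilting modules for $p$-regular partitions of $n$ with at most $N$ parts are summands of $V^{\otimes n}$, and the map $kS_n\to\End_G(V^{\otimes n})$ is surjective; see \cite[Chapter II.E]{Ja}. By Lemma \ref{lem:tilting} and Theorem \ref{thm:geometric}, it follows that
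\[ \LL(kS_n)\ge\LL\Big(\End^\bullet\Big(\bigoplus_x\cE_x\Big)\Big)\ge\LL\big(\End^\bullet(K)\big)\ge2^m. \]

The function $\lambda\mapsto\sum_i(i-1)\lambda_i$ on partitions of $n$ is strictly monotone for the dominance order, and it takes at most $n^2$ values. Grouping the Murphy basis \cite{Ma} by this function filters $kS_n$ in at most $n^2$ steps, with layers that are direct sums of cell modules. These are the Specht modules, up to duality. So one of them has Loewy length at least $2^m/n^2$. The Schur functor is exact and sends simple modules to simple modules or zero. It sends the Weyl modules of degree $n$ for $\GL_n$ to the duals of the Specht modules, and this gives the last claim.
\end{proof}

\begin{proof}[Proof of the Corollary]
Take $n=p^2-1$, so that all blocks of $\F_pS_n$ have weight $w<p$. Let
\[ m=\Big\lfloor\frac{\lfloor\sqrt{p-1}\rfloor}{336\log_2(p+1)}\Big\rfloor-1, \]
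which is positive for large $p$. Then $p\cdot N(m,p)^2\le p(p-1)\le n$. By Theorem B, some block has Loewy length at least $2^m$. For large $p$, this exceeds $2p>2w+1$.
\end{proof}

\end{document}
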